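\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{data}[theorem]{Data}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fbar}{\overline{\FF}_p}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Supp}{Supp}
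\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Solvable quotients in positive characteristic]{Solvable quotients of pro-$\ell$ fundamental groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic $p$ the solvable quotients of the pro-$\ell$ fundamental group of a normal variety are virtually nilpotent, unless a finite \'etale cover of the variety fibres over a hyperbolic curve. For proper varieties this includes the case $\ell=p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a normal variety over $k$ and let $\ell$ be a prime number. Varieties are integral, separated and of finite type. We write $\Pi=\Pi_X$ for the maximal pro-$\ell$ quotient of the \'etale fundamental group of $X$. Subgroups of pro-$\ell$ groups are closed, homomorphisms are continuous, and generation is meant topologically.

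\begin{ass}
If $\ell=p$, all varieties are assumed to be proper.
\end{ass}

Then $H^1(X,\FF_\ell)$ is finite, so $\Pi$ is finitely generated.

A \emph{pencil} on $X$ is a surjective morphism $f:X\to C$ to a smooth curve such that $k(C)$ is algebraically closed in $k(X)$. We identify pencils which differ by an isomorphism of the base. The fundamental group of the normalized geometric generic fibre maps onto a normal subgroup $N_f\subset\Pi$. One should think of $\Pi/N_f$ as the fundamental group of $C$ with the orbifold structure given by the multiple fibres, see Section~\ref{sec:pencils} and Remark~\ref{rmk:orb}. We call $f$ \emph{hyperbolic} if $\Pi/N_f$ is not virtually abelian.

Over the complex numbers, pencils govern the solvable quotients of the fundamental group. Delzant \cite{Dz10} proved that if the fundamental group of a compact K\"ahler manifold has a solvable quotient which is not virtually nilpotent, then a finite \'etale cover fibres over a curve of genus at least two. He deduced this from a description of the Bieri--Neumann--Strebel invariant, which tells which subgroups containing the commutator subgroup are finitely generated. Earlier cases are due to Arapura--Nori \cite{AN99} and Napier--Ramachandran \cite{NR01}, among others, and Rogov \cite{Rog24} extended both results to smooth quasi-projective varieties. The pencils are obtained there from the leaves of holomorphic one-forms.

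In characteristic $p$ some restrictions on fundamental groups follow from weights and from the hard Lefschetz theorem, see \cite{Pri04} and \cite{Ara15}, but these arguments do not produce pencils. In this note we prove the pro-$\ell$ analogs of the theorems of Delzant and Rogov.

\begin{theorem}\label{thm:main}
The following are equivalent:
\begin{itemize}
\item[1)] $\Pi$ has a solvable quotient which is not virtually nilpotent;
\item[2)] for some open subgroup of $\Pi$, the corresponding finite \'etale cover $Y$ of $X$ has a pencil $Y\to C$ with $\Pi_C$ non-abelian.
\end{itemize}
In particular, if $\Pi$ is solvable then it is virtually nilpotent.
\end{theorem}

For $\ell\ne p$ the condition on $C$ says that $C$ is a hyperbolic curve, and for $\ell=p$ that its $p$-rank is at least two. The geometric content of Theorem~\ref{thm:main} is the following.

\begin{theorem}\label{thm:bns}\mbox{}
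\begin{itemize}
\item[1)] There are only finitely many hyperbolic pencils $f:X\to C$ with $\Pi_C\neq1$.
\item[2)] A subgroup $N\subset \Pi$ containing $[\Pi,\Pi]$ is finitely generated if and only if $f_*(N)$ is open in $\Pi_C$ for each of these pencils.
\end{itemize}
\end{theorem}

Some hypothesis on the singularities is needed. Indeed, a connected union of linear subspaces of a projective space can have the completion of any finitely presented group as its fundamental group. The pro-$\ell$ completion of $\langle x,y\mid xyx^{-1}=y^{1+\ell}\rangle$ is solvable, but not virtually nilpotent.

The case $\ell=p$ has no counterpart over the complex numbers, and we single out two consequences.

\begin{corollary}\label{cor:p}
Let $\ell=p$, so that $X$ is proper.
\begin{itemize}
\item[1)] If $X$ has no hyperbolic pencil with a base of positive $p$-rank, then $\dim H^1(Y,\FF_p)$ is bounded as $Y$ runs through the connected abelian \'etale covers of $X$ of $p$-power degree.
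\item[2)] If $\Pi$ maps onto a free pro-$p$ group of rank $r\ge2$, then $X$ has a pencil with a base of $p$-rank at least $r$.
\end{itemize}
\end{corollary}

Let us describe the proof of Theorem~\ref{thm:bns} for $X$ smooth and projective over $\Fbar$, with Albanese variety $A$. Finite generation is controlled by the support of the mod $\ell$ Alexander module, a closed subset of the spectrum of $\FF_\ell[[T_\ell A]]$. This subset is stable under Frobenius, so its components are formal subtori by a rigidity theorem of Chai \cite{Cha08}, see Section~\ref{sec:rigid}.

The main point is to pass from a formal subtorus to a curve. The subtorus defines a tower of \'etale isogenies $B_n\to B$ of a quotient $B$ of $A$, and $\dim H^1(X\times_BB_n,\FF_\ell)$ grows linearly in the degree. As in Tate's article \cite{Tat66}, infinitely many of the $B_n$ are isomorphic. We deduce in Section~\ref{sec:isog} that $B_n$ carries ample divisors which are very small compared with those pulled back from $B$. If the image of $X$ in $B$ had dimension at least two, these divisors would cut out curves of small genus which carry the whole pro-$\ell$ fundamental group. This contradicts linear growth, see Section~\ref{sec:finite}. Arbitrary ground fields are treated in Section~\ref{sec:general}.

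The technique of proving linearity of jumping loci by Galois invariance, and of identifying the subtori by Tate's conjecture, is due to Esnault--Kerz \cite{EK20}. For jumping loci with $\overline\QQ_\ell$-coefficients in characteristic $p\neq\ell$ see Weissauer \cite{Wei16}, Esnault--Kerz \cite{EK21} and Li \cite{Li26}. These loci do not record a quotient such as $\FF_\ell[[\ZZ_\ell]]\rtimes\ZZ_\ell$, which is why we work modulo $\ell$. For finite coefficients and $\ell\ne p$, generic vanishing on abelian varieties is studied by Roy Choudhury--Shuddhodan \cite{RS26}. We do not use these results.

\smallskip

Let $P_n(g)$ be the pure braid group on $n$ strands of a closed oriented surface of genus $g$. Arapura \cite[Question~4.1]{Ara20} asks whether, for $g\ge1$ and $n\ge2$, its prime to $p$ completion can be the prime to $p$ fundamental group of a smooth projective variety in characteristic $p$. In Section~\ref{sec:braid} we show that it cannot.

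\begin{corollary}\label{cor:braid}
If $X$ is smooth and projective, $\ell\ne p$, $g\ge1$ and $n\ge2$, then $\Pi$ is not isomorphic to the pro-$\ell$ completion of $P_n(g)$.
\end{corollary}

\section{Some pro-$\ell$ group theory}\label{sec:groups}

For a pro-$\ell$ group $G$ we let $d(G)=\dim H^1(G,\FF_\ell)$ be the minimal number of generators. By a \emph{class} on $G$ we mean a homomorphism $G\to\ZZ_\ell$.

\begin{definition}
A class on a finitely generated pro-$\ell$ group is \emph{exceptional} if its kernel is not finitely generated.
\end{definition}

A pro-$\ell$ group and an open subgroup of it are finitely generated at the same time. So an exceptional class stays exceptional under pullback along a homomorphism with open image, and a class is exceptional if its restriction to an open subgroup is.

We say that $Q$ has \emph{deficiency at least two} if it has a pro-$\ell$ presentation with $r<\infty$ generators and at most $r-2$ relations.

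\begin{lemma}\label{lem:def}
Let $Q$ have deficiency at least two.
\begin{itemize}
\item[1)] An open subgroup $U$ of index $n$ has deficiency at least two, and $U^\ab$ has rank $>n$.
\item[2)] A finitely generated normal subgroup of $Q$ is finite or open.
\item[3)] Every non-zero class on $Q$ is exceptional.
\end{itemize}
\end{lemma}

\begin{proof}
By Schreier's formula $U$ has a presentation with $n(r-1)+1$ generators and at most $n(r-2)$ relations. This gives 1).

Let $N$ be normal and finitely generated. For $U$ open and normal put $m=[N:N\cap U]$ and $m'=[Q:NU]$. Then
\[
mm'<d(U)\le d(N\cap U)+d(NU/N)\le m\,d(N)+m'\,d(Q).
\]
So $m$ and $m'$ cannot both be large, which gives 2). If a non-zero class had finitely generated kernel, the kernel would be finite by 2). Then $Q$ would have an open procyclic subgroup, contrary to 1).
\end{proof}

For a smooth curve $C$ the group $\Pi_C$ is free or a pro-$\ell$ surface group. For $\ell=p$ it is free, of rank the $p$-rank of $C$. So $\Pi_C$ is torsion free, it has a non-zero class unless it is trivial, and it has deficiency at least two unless it is abelian.

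\begin{data}\label{data:alex}
Until the end of Section~\ref{sec:solv}, $\Pi$ is any finitely generated pro-$\ell$ group. We attach to it:
\begin{itemize}
\item the quotient $H$ of $\Pi^\ab$ by its torsion, the rank $b$ of $H$, and the kernel $K=K_\Pi$ of $\Pi\to H$;
\item the local ring $R=\FF_\ell[[H]]$, its maximal ideal $\fm$, and the $R$-module $M=K^\ab/\ell$;
\item for a subgroup $H'\subset H$, its preimage $\Pi(H')\subset\Pi$ and the kernel $I(H')$ of $R\to\FF_\ell[[H/H']]$.
\end{itemize}
\end{data}

We call $H'$ \emph{saturated} if $H/H'$ is torsion free. Then $I(H')$ is prime. The exact sequence
\[
H_2(H',\FF_\ell)\to M/I(H')M\to H_1(\Pi(H'),\FF_\ell)\to H'/\ell\to0
\]
shows that $\Pi(H')$ is finitely generated if and only if $M/I(H')M$ is finite, and that
\begin{equation}\label{eq:five}
d(\Pi(H'))\ge\dim_{\FF_\ell} M/I(H')M-b^2.
\end{equation}
Taking $H'=H$ we see from Nakayama's lemma that $M$ is a finitely generated $R$-module.

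\begin{lemma}\label{lem:growth}
Let $H_0\subset H$ be saturated with $I(H_0)\in\Supp M$. Then
\[
d(\Pi(H'))\ge[H:H']-b^2
\]
for every open subgroup $H'\supset H_0$. Every non-zero class vanishing on $H_0$ is exceptional.
\end{lemma}

\begin{proof}
The module $M/I(H_0)M$ has positive rank over the domain $\FF_\ell[[H/H_0]]$, which is free of rank $[H:H']$ over the local domain $\FF_\ell[[H'/H_0]]$. Over the latter ring it therefore needs at least $[H:H']$ generators. Now apply \eqref{eq:five}.

If a non-zero class $\chi$ vanishing on $H_0$ had finitely generated kernel, then $d(\Pi(H'))$ would be bounded for $H'=\chi^{-1}(\ell^n\ZZ_\ell)$, $n\ge 0$.
\end{proof}

\section{Invariant prime ideals in Iwasawa algebras}\label{sec:rigid}

The following proposition is a form of Chai's rigidity theorem \cite{Cha08}. We need it for a single automorphism, so we include a proof, which follows his method.

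\begin{proposition}\label{prop:chai}
Let $\sigma$ be an automorphism of $H$ no eigenvalue of which is a root of unity. Let $I\subset R$ be a prime ideal with $\sigma(I)=I$. Then $I=I(H_0)$ for a saturated $\sigma$-stable subgroup $H_0$.
\end{proposition}

We may assume $I\ne\fm$. Put $\bar R=R/I$ and consider the continuous ring homomorphisms
\[
e_n:\bar R\,\widehat\otimes_{\FF_\ell}\bar R\to\bar R,\qquad x\otimes y\mapsto xy^{\ell^n}.
\]

\begin{lemma}\label{lem:graph}
If $e_n(g)\in\fm^{\ell^{2n}}\bar R$ for all $n$, then $g=0$.
\end{lemma}

\begin{proof}
Choose a discrete valuation ring dominating $\bar R$, with valuation $v$ and uniformizer $u$. The ideals $J_j=\{x\in\bar R\mid v(x)\ge j\}$ are open with intersection zero. By compactness they define the topology of $\bar R$. So if $g\ne0$, there is a largest $j$ with $g\in\bar R\,\widehat\otimes J_j$. Write
\[
g=\sum_{i=1}^m x_i\otimes y_i+g',\qquad g'\in\bar R\,\widehat\otimes J_{j+1},
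\]
where the $x_i$ are not all zero and the $y_i\in J_j$ are $\FF_\ell$-linearly independent modulo $J_{j+1}$.

Let $c=\min_iv(x_i)$ and let $\alpha_i$, $\beta_i$ be the residue classes of $x_i/u^c$, $y_i/u^j$. The $\beta_i$ are $\FF_\ell$-linearly independent, so for each $n$ the Moore matrix $(\beta_i^{\ell^{n+h}})_{1\le i,h\le m}$ is invertible. Hence $\sum_i\alpha_i\beta_i^{\ell^n}\neq0$ for infinitely many $n$. For such $n$ with $\ell^n>c$ we get $v(e_n(g))=c+j\ell^n$, which is eventually smaller than $\ell^{2n}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chai}]
Some power $\tau$ of $\sigma$ has the form $\exp(\theta)$ with $\theta\in\ell^2\End(H)$, and $\theta$ is injective by assumption. We have $\tau^{\ell^n}\in 1+\ell^n\theta+\ell^{2n}\End(H)$. Writing $[h]\in R$ for the image of $h\in H$, we get
\[
[\tau^{\ell^n}h]\equiv[h]\,[\theta h]^{\ell^n}\mod\fm^{\ell^{2n}}.
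\]
Define $\delta:R\to\bar R\,\widehat\otimes\bar R$ by $[h]\mapsto[h]\otimes[\theta h]$. By linearity and continuity $e_n(\delta g)\equiv\tau^{\ell^n}g$ modulo $\fm^{\ell^{2n}}\bar R$ for all $g\in R$. So Lemma~\ref{lem:graph} gives $\delta(I)=0$.

The ring $R$ is dual to the space $\mathcal C(H)$ of continuous functions $H\to\FF_\ell$. Let $V\subset\mathcal C(H)$ be the annihilator of $I$. It contains the constants and is stable under translations. The equation $\delta(I)=0$ gives
\[
\phi\cdot(\psi\circ\theta)\in V\qquad\text{for all }\phi,\psi\in V.
\]
So $V$ contains the algebra generated by the functions $\psi\circ\theta$. This algebra is stable under translations, hence by Stone--Weierstrass it equals $\mathcal C(H/H')$ for a subgroup $H'$. In particular $\psi(\theta h)=\psi(0)$ for $\psi\in V$ and $h\in H'$. Applying this to all translates of $\psi$, we obtain $\mathcal C(H/H')\subset V\subset\mathcal C(H/\theta H')$, that is
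\[
I(\theta H')\subset I\subset I(H').
\]
Thus $\theta H'\subset H'$, with finite index as $\theta$ is injective. Let $H_0$ be the saturation of $H'$. For $h\in H_0$ and $m$ large, $([h]-1)^{\ell^m}=[\ell^mh]-1$ lies in $I$. As $I$ is prime, $I=I(H_0)$. Finally $H_0=\{h\mid[h]-1\in I\}$ is stable under $\sigma$.
\end{proof}

\begin{definition}
An automorphism $\sigma$ of $\Pi$ is \emph{of Frobenius type} if for every open subgroup $U$ and every $m\ge1$ with $\sigma^m(U)=U$, the map $\sigma^m$ fixes no non-zero vector of $U^\ab\otimes\QQ_\ell$.
\end{definition}

Every open subgroup is stable under a power of $\sigma$, so it has an automorphism of Frobenius type as well.

\begin{corollary}\label{cor:lin}
Assume that $\Pi$ has an automorphism $\sigma$ of Frobenius type.
\begin{itemize}
\item[1)] The minimal primes of $\Supp M$ other than $\fm$ are of the form $I(H_1),\dots,I(H_s)$, where the $H_i\subsetneq H$ are saturated and stable under a power of $\sigma$.
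\item[2)] A non-zero class is exceptional if and only if it vanishes on some $H_i$.
\item[3)] A subgroup $N\supset[\Pi,\Pi]$ is finitely generated if and only if no exceptional class vanishes on it.
\end{itemize}
\end{corollary}

\begin{proof}
As $\sigma$ acts semi-linearly on $M$, it permutes the minimal primes of the support. So 1) follows from Proposition~\ref{prop:chai}.

We have $R/(I(H')+I(H_i))=\FF_\ell[[H/(H'+H_i)]]$. Hence $M/I(H')M$ is infinite if and only if $H'+H_i$ has infinite index for some $i$. For $H'$ the kernel of a class this is 2). For 3) take for $H'$ the image of $N$, and note that $N$ is open in $\Pi(H')$.
\end{proof}

\section{Criterion for a solvable quotient to be virtually nilpotent}\label{sec:solv}

We use the following facts on $\ell$-adic analytic pro-$\ell$ groups $N$, see \cite{DDMS}. They are finitely presented and have an open uniform, hence torsion free, subgroup. All their subgroups are finitely generated, and $\FF_\ell[[N]]$ is noetherian. This class of groups is stable under extensions, so it contains the finitely generated nilpotent groups.

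\begin{proposition}\label{prop:solv}
Assume that $\Pi$ has an automorphism $\sigma$ of Frobenius type and that no open subgroup of $\Pi$ has an exceptional class. Then every solvable quotient $G$ of $\Pi$ is virtually nilpotent.
\end{proposition}

The first step below replaces the theorem of Groves used in \cite{Dz10}. The idea of the second step is that of \cite{AN99}.

\begin{proof}
The hypotheses pass to open subgroups $U$ of $\Pi$. By Corollary~\ref{cor:lin}~3) all the groups $K_U$ are finitely generated.

We argue by induction on the derived length. Let $A$ be the last non-trivial term of the derived series of $G$. After passing to an open subgroup we may assume that $N=G/A$ is nilpotent.

\smallskip

\emph{Step 1: $A$ is finitely generated.} As $N$ is finitely presented, $A/\ell$ is a finitely generated $\FF_\ell[[N]]$-module. Suppose that it is infinite. By noetherianity it has an infinite quotient module $P$ all of whose proper quotients are finite. Then $P$ has no non-zero finite submodule.

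The image $\bar N$ of $N$ in $\Aut(P)$ is infinite and nilpotent, so it has a central element $z$ of infinite order. The submodule $(z-1)P$ is non-zero, hence of finite index. So $P$ is finitely generated over $\FF_\ell[[t]]$, where $t=z-1$. It is free, since its torsion is a finite submodule. Thus $\bar N\subset{\rm GL}_r(\FF_\ell[[t]])$. By the Lie--Kolchin theorem some open subgroup $\bar N_1\subset\bar N$ is triangular over an algebraic closure of $\FF_\ell((t))$, and we may take $\bar N_1$ torsion free. Unipotent matrices have finite order in characteristic $\ell$, so $\bar N_1$ is abelian.

Let $U\subset\Pi$ be the preimage of $\bar N_1$. Then $K_U$ acts trivially on $P$. Let $K'$ be the image of $K_U$ in $G/\ker(A\to P)$, which is an extension of $N$ by $P$. As $K'\cap P$ is central in $K'$, the group $K'$ is nilpotent. It is finitely generated, so the elementary abelian group $K'\cap P$ is finite. But $K'$ contains the image of $[U,U]$, and thus the infinite group $(z^m-1)P$, where $m\ge1$ is such that $z^m\in\bar N_1$. This contradiction shows that $A/\ell$ is finite.

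\smallskip

\emph{Step 2.} Now $G$ is analytic, and we may assume that it is uniform. Its Lie algebra $\mathfrak g$ over $\QQ_\ell$ is solvable, so $\mathfrak n=[\mathfrak g,\mathfrak g]$ is nilpotent. The image of $K$ in $G$ contains $[G,G]$ with finite index, so its Lie algebra is $\mathfrak n$. The logarithm induces a $\Pi$-equivariant surjection
\[
K^\ab\otimes\QQ_\ell\to\mathfrak n/[\mathfrak n,\mathfrak n].
\]
Only finitely many characters of $H$ occur in $K^\ab\otimes\overline\QQ_\ell$, and $\sigma$ permutes them. So for some $m\ge1$ they are trivial on the open subgroup $(\sigma^m-1)H$. It follows that $\mathfrak g$ acts by nilpotent operators on $\mathfrak n/[\mathfrak n,\mathfrak n]$, and hence on all lower central quotients of $\mathfrak n$. By Engel's theorem $\mathfrak g$ is nilpotent, and so is $G$.
\end{proof}

\section{Pencils}\label{sec:pencils}

We return to $\Pi=\Pi_X$. Let $\Omega$ be an algebraic closure of $k(X)$. As $X$ is normal, $\Pi$ is a quotient of $\Gamma=\Aut(\Omega/k(X))$. In particular a dominant morphism of normal varieties induces a homomorphism with open image.

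For a subfield $\Omega_0\subset\Omega$ put $\Gamma(\Omega_0)=\Aut(\Omega/k(X)\Omega_0)$. For a pencil $f:X\to C$ let $\Omega_f\subset\Omega$ be the algebraic closure of $k(C)$. It determines $f$, and $N_f$ is the image of $\Gamma(\Omega_f)$ in $\Pi$. We say that a homomorphism on $\Pi$ \emph{factors through} $f$ if it factors through the surjection $f_*:\Pi\to\Pi_C$. Note that any morphism from $X$ with one-dimensional image factors through a pencil.

\begin{lemma}\label{lem:orb}
Let $f:X\to C$ be a pencil.
\begin{itemize}
\item[1)] $N_f$ is normal and finitely generated.
\item[2)] A homomorphism from $\Pi/N_f$ to a torsion free pro-$\ell$ group factors through $\Pi_C$.
\item[3)] There is an open subgroup $U\supset N_f$ such that the corresponding cover $Y$ has a pencil $Y\to C'$ which induces an isomorphism $U/N_f\simeq\Pi_{C'}$.
\item[4)] A non-zero class which factors through $f$ is exceptional if and only if $f$ is hyperbolic.
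\end{itemize}
\end{lemma}

\begin{proof}
The group $\Gamma(\Omega_f)$ is the kernel of the surjection $\Gamma\to\Aut(\Omega_f/k(C))$. Moreover $N_f$ is a quotient of the pro-$\ell$ fundamental group of a normal variety over $\Omega_f$. This shows 1). It also shows that $\Pi/N_f$ is the Galois group of the largest pro-$\ell$ Galois extension $E/k(C)$ for which $k(X)E$ is unramified over $X$.

Let $C'\to C$ correspond to a finite Galois subextension of $E$, with ramification index $e$ over $c\in C$. The associated \'etale cover of $X$ maps to $C'$, so $e$ divides the multiplicity of every component of the divisor $f^{-1}(c)$. Hence the inertia groups in $\Pi/N_f$ are finite. The quotient by them is $\Pi_C$, which gives 2).

Since $k(C)$ is algebraically closed in $k(X)$, it is not contained in $k(X)^p$. So $f$ is smooth on a dense open subset of $X$, and the inertia is trivial for almost all $c$. Choose an open normal subgroup $U/N_f$ which meets all inertia groups trivially, and let $C'\to C$ be the corresponding cover. Then $E$ is unramified over $C'$. By its maximality it is the largest pro-$\ell$ extension of $k(C')$ with this property. This gives 3).

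By 1) and 3), a class as in 4) is exceptional if and only if the class it induces on $\Pi_{C'}$ is. By Lemma~\ref{lem:def} this happens if and only if $\Pi_{C'}$ is non-abelian, which means that $f$ is hyperbolic.
\end{proof}

\begin{lemma}\label{lem:up}
Let $\rho:\Pi\to Q$ be surjective, with $Q$ torsion free of deficiency at least two. If $\chi\circ\rho$ factors through a pencil $f$ for some non-zero class $\chi$ on $Q$, then $\rho$ factors through $f$.
\end{lemma}

\begin{proof}
The group $\rho(N_f)$ is normal, finitely generated and of infinite index. By Lemma~\ref{lem:def} it is finite, hence trivial. Apply Lemma~\ref{lem:orb}~2).
\end{proof}

\begin{lemma}\label{lem:desc}
Let $\rho:\Pi\to Q$ be a non-trivial homomorphism to a torsion free pro-$\ell$ group.
\begin{itemize}
\item[1)] $\rho$ factors through at most one pencil.
\item[2)] Let $Y\to X$ be a dominant, generically finite morphism of normal varieties. If the pullback of $\rho$ to $\Pi_Y$ factors through a pencil on $Y$, then $\rho$ factors through a pencil on $X$.
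\end{itemize}
\end{lemma}

\begin{proof}
We claim that there is at most one algebraically closed field $k\subset\Omega_0\subset\Omega$ of transcendence degree one over $k$ such that $\rho$ is trivial on $\Gamma(\Omega_0)$. This implies 1).

Suppose that $\Omega_1$ is a second one. Choose $t_i\in\Omega_i\smallsetminus k$ and put $L=k(X)(t_0,t_1)$. The kernel of
\[
\Aut(\Omega/L)\to\Aut(\Omega_0/k(t_0))
\]
lies in $\Gamma(\Omega_0)$. The subgroup $\Aut(\Omega/L\Omega_1)$ of $\Gamma(\Omega_1)$ has open image, because $L\Omega_1$ is finitely generated over $\Omega_1(t_0)$, and $k(t_0)$ is algebraically closed in $\Omega_1(t_0)$. So $\rho$ is trivial on an open subgroup of $\Gamma$, hence trivial. This proves the claim.

In 2) embed $k(Y)$ in $\Omega$, and let $\Omega_0$ be the field attached to the pencil on $Y$. Then $\rho$ is trivial on an open subgroup of $\Gamma(\Omega_0)$, hence on $\Gamma(\Omega_0)$. By the claim $\Omega_0$ is stable under $\Gamma$. So the minimal polynomial over $k(X)$ of an element of $\Omega_0\smallsetminus k$ has its coefficients in $\Omega_0$. It follows that $k(X)\cap\Omega_0$ is the function field of a smooth projective curve $\bar C$.

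Let $\tilde X$ be the normalization of the closure of the graph of $X\dashrightarrow\bar C$. It has a pencil $\tilde X\to C\subset\bar C$, through which the pullback of $\rho$ factors by Lemma~\ref{lem:orb}~2). A curve in a fibre of $\tilde X\to X$ would dominate $C$. The fundamental group of its normalization would have open image in $\Pi_C$ and trivial image in $\Pi$, and $\rho$ would be trivial. So $\tilde X\to X$ is finite and birational, hence an isomorphism.
\end{proof}

\section{On isogenies of semi-abelian varieties}\label{sec:isog}

In this section and the next one $k=\Fbar$. A semi-abelian variety $B$ over $k$ is isogenous to the product of a torus and an abelian variety, as its extension class is torsion. So $\End(B)_\QQ$ is semi-simple. We put $T_\ell B=\varprojlim B[\ell^n](k)$ and $V_\ell B=T_\ell B\otimes\QQ_\ell$, also for $\ell=p$.

\begin{data}\label{data:tower}
We are given a semi-abelian variety $B\neq 0$, abelian if $\ell=p$, and a saturated subgroup $\Lambda\subset T_\ell B$ such that
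\begin{itemize}
\item $\Lambda$ is stable under the Frobenius of a model of $B$ over a finite field;
\item $\Lambda$ does not contain $T_\ell B'$ for any semi-abelian subvariety $B'\ne0$.
\end{itemize}
We let $\phi_n:B_n\to B$ be the \'etale isogeny with $\phi_n(T_\ell B_n)=\Lambda+\ell^nT_\ell B$.
\end{data}

\begin{proposition}\label{prop:small}
The increasing union $\Delta=\bigcup_n\Hom(B_n,B)\phi_n^{-1}$ is dense in $\End(B)_\RR$. In particular, given a neighborhood of $0$, for all large $n$ there is an isogeny $\psi:B_n\to B$ such that $\psi\phi_n^{-1}$ lies in this neighborhood.
\end{proposition}

\begin{proof}
Choose a model of $B$ over $\FF_q$ with split toric part and with $\Lambda$ stable under Frobenius. Then all $B_n$ descend to $\FF_q$, with split toric part. Over $\FF_q$ there are only finitely many abelian varieties of a given dimension, by a theorem of Zarhin \cite[Cor.~18.9]{Mil86}, and each has only finitely many extensions by a given split torus. So infinitely many $B_n$ are isomorphic to one semi-abelian variety $B'$.

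Let $\tr$ be the trace of the regular representation of $\End(B)_\QQ$. By semi-simplicity the pairing
\[
\Hom(B',B)\times\Hom(B,B')\to\ZZ,\qquad(\psi,u)\mapsto\tr(\psi u)
\]
has a discriminant $e\ne0$.

Suppose that the subgroup $\Delta$ is not dense. Then there is a non-zero $y\in\End(B)_\RR$ with $\tr(\Delta y)\subset\ZZ$. The element $\phi_n^{-1}y\in\Hom(B,B_n)_\RR$ pairs integrally with $\Hom(B_n,B)$. So $e\phi_n^{-1}y\in\Hom(B,B_n)$ whenever $B_n\simeq B'$. Thus $ey$ is a non-zero endomorphism of $B$ which factors through infinitely many $\phi_n$, and it maps $T_\ell B$ into $\Lambda$. As $\Lambda$ is saturated, it contains the Tate module of the image of $ey$. This contradicts Data~\ref{data:tower}.

The last assertion follows because the invertible elements of $\End(B)_\RR$ are open and dense.
\end{proof}

\section{Varieties over $\Fbar$}\label{sec:finite}

We use Data~\ref{data:alex} for $\Pi=\Pi_X$. We call $X$ \emph{good} if $X=\bar X\smallsetminus D$, where $\bar X$ is smooth and projective and $D$ is a simple normal crossings divisor, empty if $\ell=p$. Over any algebraically closed field, every variety has a good alteration \cite[Thm.~4.1]{dJ96}.

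A model of $X$ over a finite field with a rational base point gives a Frobenius automorphism $\sigma$ of $\Pi$.

\begin{lemma}\label{lem:alb}\mbox{}
\begin{itemize}
\item[1)] If $X$ is good, there is a morphism $X\to G$ to a semi-abelian variety, abelian if $X$ is proper, which induces an isomorphism $H\simeq T_\ell G$.
\item[2)] For any normal $X$ the automorphism $\sigma$ is of Frobenius type.
\end{itemize}
\end{lemma}

\begin{proof}
For a smooth projective variety over any algebraically closed field, the Albanese morphism identifies $H\otimes\QQ_\ell$ with $V_\ell\Alb$, for all $\ell$, see \cite[Lem.~5]{KL81}.

If $D\ne\varnothing$, the Gysin sequence identifies $H^1(X,\QQ_\ell)/H^1(\bar X,\QQ_\ell)$ with the $\QQ_\ell$-span of the divisors supported on $D$ which are algebraically equivalent to zero. Over $\Fbar$ a multiple of such a divisor is principal. So a basis of $\mathcal O(X)^\times/k^\times$ gives a morphism $X\to\Gm^t\times\Alb(\bar X)$ which embeds $H$ in the Tate module with finite index. For $G$ take the corresponding \'etale cover. This proves 1).

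Let $U\subset\Pi$ be open, and apply 1) to a good alteration of the corresponding cover. We see that $U^\ab\otimes\QQ_\ell$ is a quotient of some $V_\ell G$, equivariantly for a power of Frobenius. No eigenvalue of Frobenius on $V_\ell G$ is a root of unity, as $G$ has finitely many points over each finite field. This proves 2).
\end{proof}

So the subgroups $H_i$ of Corollary~\ref{cor:lin} are defined.

\begin{proposition}\label{prop:key}
For each $i$ the homomorphism $\Pi\to H/H_i$ factors through a pencil.
\end{proposition}

\begin{proof}
Let $Y\to X$ be a good alteration. The non-zero classes vanishing on $H_i$ pull back to exceptional classes on $\Pi_Y$. A $\QQ_\ell$-vector space is not a finite union of proper subspaces, so by Corollary~\ref{cor:lin}~2) they all vanish on one and the same of the subgroups attached to $\Pi_Y$. By Lemma~\ref{lem:desc} we may therefore assume that $X$ is good.

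Let $X\to G$ be as in Lemma~\ref{lem:alb}. Let $G'\subset G$ be the largest semi-abelian subvariety with $T_\ell G'\subset H_i$. Then $B=G/G'$ and $\Lambda=H_i/T_\ell G'$ are as in Data~\ref{data:tower}. The homomorphism $\Pi\to H/H_i$ factors through the map induced by $g:X\to B$. In particular $g$ is not constant, and it suffices to show that its image has dimension one. Suppose that this dimension is at least two.

We use Bertini's theorem in the following form \cite[Thm.~6.3]{Jou83}: if a morphism from a variety to a projective space has an image of dimension at least two, then the preimage of a general hyperplane is irreducible. We apply it to the maximal elementary abelian \'etale $\ell$-cover, which we call the Frattini cover. A morphism is surjective on pro-$\ell$ fundamental groups if the pullback of the Frattini cover of its target is connected.

\smallskip

\emph{Step 1: a tower of surfaces.} Cutting $\bar X$ by general hyperplanes we find a good surface $S\subset X$ such that $g(S)$ has dimension two and $\Pi_S\to\Pi$ is surjective. We change notation and write $S=\bar S\smallsetminus D$.

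Put $S_n=S\times_BB_n$. It is a connected \'etale cover of $S$ of degree $\nu=[H:H_i+\ell^nH]$, and $\Pi_{S_n}$ maps onto $\Pi(H_i+\ell^nH)$. By Lemma~\ref{lem:growth}
\begin{equation}\label{eq:lower}
d(\Pi_{S_n})\ge\nu-b^2.
\end{equation}
The cover is tame along $D$. So the normalization of $\bar S$ in $S_n$ has only toric singularities, which lie over the crossings of $D$. A toric resolution gives a smooth projective surface $\pi:\bar S_n\to\bar S$ with reduced boundary $D_n=\bar S_n\smallsetminus S_n$, and
\[
K_{\bar S_n}+D_n=\pi^*(K_{\bar S}+D).
\]

\emph{Step 2: a small linear system.} Fix an isogeny $\iota:B\to\Gm^t\times A$, with $A$ an abelian variety, and a very ample divisor $L$ on $A$. Write $\iota g|_S=(u_1,\dots,u_t,g_A)$. The map $g_A$ extends to $\bar S$. Fix an ample divisor $W$ on $\bar S$ such that
\[
W-(K_{\bar S}+D)\quad\text{and}\quad W-(g_A^*L+D)
\]
are nef. Fix a rational number $0<\epsilon<1/(4W^2)$.

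Let $\psi:B_n\to B$ be an isogeny and write
\[
\iota\psi\phi_n^{-1}\iota^{-1}=((x_{jm}),x_A)\in{\rm M}_t(\QQ)\times\End(A)_\QQ.
\]
The composite $h=(v_1,\dots,v_t,h_A)$ of $S_n\to B_n$ with $\iota\psi$ has an image of dimension two. On $\bar S_n$ we have
\[
\dv(v_j)=\sum_mx_{jm}\,\pi^*\dv(u_m),\qquad h_A^*L\equiv\pi^*g_A^*x_A^*L,
\]
where $\equiv$ is numerical equivalence. The class $x_A^*L$ is a quadratic function of $x_A$. So by Proposition~\ref{prop:small}, for all large $n$ we can choose $\psi$ such that
\[
\dv(v_j)\ge-\epsilon\,\pi^*D\ \text{ for all }j,\qquad\epsilon\,\pi^*g_A^*L-h_A^*L\ \text{ is nef}.
\]

Embed $\Gm^t\times A\subset\mathbb P^t\times A$ in a projective space by $\mathcal O(1)\boxtimes\mathcal O(L)$. Via $h$ the hyperplanes define a linear system on $\bar S_n$ without fixed components. Its class is $Z=P+h_A^*L$, where $P$ is the smallest effective divisor with $P+\dv(v_j)\ge0$ for all $j$. Thus $Z$ is nef. As $P\le\epsilon\,\pi^*D$, the class $\epsilon\,\pi^*W-Z$ is the sum of an effective class and a nef class.

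\smallskip

\emph{Step 3: the genus estimate.} A general member of the linear system contains no component of $D_n$. By Bertini's theorem its support is an irreducible curve $Z_0$, and the preimage of $Z_0\cap S_n$ in the Frattini cover of $S_n$ is irreducible. So $\Pi_C\to\Pi_{S_n}$ is surjective, where $C$ is the normalization of $Z_0\cap S_n$.

The member may be non-reduced, but its class $Z$ is a positive integral multiple of $Z_0$. Hence $Z_0$ is nef, and $Z_0\cdot F\le\epsilon\,\pi^*W\cdot F$ for every nef class $F$. This gives
\[
Z_0\cdot\pi^*W\le\epsilon\nu W^2,\qquad Z_0^2\le\epsilon^2\nu W^2.
\]
The genus of $C$ is at most the arithmetic genus of $Z_0$, and $C$ has at most $Z_0\cdot D_n$ points at infinity. By adjunction
\[
d(\Pi_{S_n})\le d(\Pi_C)\le2+Z_0^2+Z_0\cdot(K_{\bar S_n}+D_n)\le2+2\epsilon\nu W^2\le2+\nu/2.
\]
For large $n$ this contradicts \eqref{eq:lower}.
\end{proof}

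\section{Arbitrary ground fields}\label{sec:general}

Now $k$ is again any algebraically closed field of characteristic $p$. Spread $X$ out to a morphism $q:\mathcal X\to\mathcal S$, where $\mathcal S$ is a smooth connected $\FF_p$-scheme of finite type with function field $k_0\subset k$. After shrinking $\mathcal S$ the geometric fibres are normal varieties, which are proper, or smooth and projective, if $X$ is.

\begin{lemma}\label{lem:sp}
After shrinking $\mathcal S$, there is for every $s\in\mathcal S(\Fbar)$ a specialization isomorphism $\Pi_X\simeq\Pi_{X_s}$, functorial in $\mathcal X$.
\end{lemma}

\begin{proof}
We can arrange that the sheaves $R^jq_*\FF_\ell$ are locally constant and commute with base change. For $\ell\ne p$ this is \cite[Th.~finitude, 1.9]{Del77}, and for $\ell=p$ it is proper base change. Let $\tilde{\mathcal X}$ be the pullback of $\mathcal X$ to the strict henselization of $\mathcal S$ at $s$, which we embed in $k$. Both maps $X\to\tilde{\mathcal X}\leftarrow X_s$ induce isomorphisms on $\FF_\ell$-cohomology.

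For a connected noetherian scheme $Y$ we have $H^1(\Pi_Y,\FF_\ell)=H^1(Y,\FF_\ell)$ and $H^2(\Pi_Y,\FF_\ell)\subset H^2(Y,\FF_\ell)$. A homomorphism of pro-$\ell$ groups which is bijective on $H^1$ and injective on $H^2$ is an isomorphism \cite[1.6.15]{NSW}. So both maps induce isomorphisms on pro-$\ell$ fundamental groups.
\end{proof}

In particular $\Pi$ has an automorphism of Frobenius type, and Corollary~\ref{cor:lin} applies to it. The subgroups $H_i$ depend only on the group $\Pi$. It remains to lift pencils from $X_s$ to $X$. We do this through part (a) of the next proposition. In characteristic zero, statements of this kind are due to Siu \cite{Siu87}, Beauville and Catanese \cite{Cat91} and Arapura \cite{Ara97}, and in pro-$\ell$ form to van Dobben de Bruyn \cite{vD21}.

\begin{proposition}\label{prop:gen}
For every normal variety $X$ over $k$ the following hold.
\begin{itemize}
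\item[(a)] Every surjection $\rho:\Pi\to F$ onto a non-abelian free pro-$\ell$ group factors through a pencil.
\item[(b)] Each homomorphism $\Pi\to H/H_i$ factors through a pencil. In particular every exceptional class does.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: (a) holds for $X$ smooth and projective.} We may assume $\dim X\ge2$. Let $a:X\to A$ be the Albanese morphism. Spread out $a$ and all endomorphisms of $A$ over $\mathcal S$. Fix a prime $\lambda\ne p$, and choose $s$ such that Lemma~\ref{lem:sp} holds for $X$ and $A$ and for both $\ell$ and $\lambda$. Then $\Alb(X_s)\to A_s$ is an isomorphism on $V_\lambda$, hence an isogeny.

Let $\chi$ be a non-zero class on $F$. By Lemma~\ref{lem:def} the class $\chi\circ\rho$ is exceptional. By Proposition~\ref{prop:key} and Lemma~\ref{lem:up}, $\rho$ factors through a pencil $f:X_s\to C$. As $\Pi_C$ is non-abelian, $C$ has genus at least two. Let $B_s\subset A_s$ be the image of the largest abelian subvariety in the kernel of $\Alb(X_s)\to\Alb(C)$. Then the image of $X_s$ in $A_s/B_s$ is a curve, $\chi\circ\rho$ vanishes on $V_\ell B_s$, and $V_\lambda B_s$ is the annihilator of $f^*H^1(C,\QQ_\lambda)$.

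We now apply Proposition~\ref{prop:key} to $X_s$ and the prime $\lambda$. Together with Lemma~\ref{lem:orb}~4) it shows that the lines in $H^1(X_s,\QQ_\lambda)$ spanned by exceptional classes fill up finitely many subspaces, each of which is the pullback of the first cohomology of the base of a pencil. By Lemma~\ref{lem:desc}~1) these subspaces meet pairwise in zero, and $f^*H^1(C,\QQ_\lambda)$ is one of them. They are determined by the pro-$\lambda$ fundamental group, on which the absolute Galois group of $k_0$ acts by outer automorphisms. So an open subgroup of this Galois group stabilizes $V_\lambda B_s\subset V_\lambda A$.

Next we argue as in \cite[Section~7]{EK20}. By the theorem of Zarhin and Mori \cite[Ch.~XII]{MB85}, $V_\lambda A$ is a semi-simple representation of this open subgroup, with commutant $\End(A)\otimes\QQ_\lambda$. So $V_\lambda B_s$ is the image of an element of $\End(A)\otimes\QQ_\lambda$. Consider the right ideal
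\[
\mathfrak a=\ker\big(\End(A)_\QQ\to\Hom(A_s,A_s/B_s)_\QQ\big).
\]
Our element lies in $\mathfrak a\otimes\QQ_\lambda$, because $\Hom(A_s,A_s/B_s)\otimes\QQ_\lambda$ injects into the homomorphisms of Tate modules. Hence an idempotent generator $e$ of $\mathfrak a$ satisfies $eV_\lambda A=V_\lambda B_s$.

Let $w\in\End(A)$ be a non-zero multiple of $1-e$. Then $B_s$ is the largest abelian subvariety of $\ker(w_s)$, so $w_sa_s(X_s)$ is a curve. For $L$ ample on $A$ and $W$ ample on $X$, the number $((wa)^*L)^2\cdot W^{\dim X-2}$ is invariant under specialization. So it vanishes, and $wa(X)$ has dimension at most one.

Finally $\chi\circ\rho$ vanishes on $V_\ell B_s$, which is the kernel of $w$ on $V_\ell A=V_\ell A_s$. So a non-zero multiple of $\chi\circ\rho$ is pulled back along $wa$, and it factors through a pencil on $X$. Lemma~\ref{lem:up} gives (a).

\smallskip

\emph{Step 2: if (a) holds for all connected finite \'etale covers of $X$, then (b) holds for $X$.} By Lemma~\ref{lem:sp} and Proposition~\ref{prop:key}, the map $\Pi\to H/H_i$ factors through a pencil on $X_s$. This pencil is hyperbolic by Lemma~\ref{lem:orb}~4). So Lemma~\ref{lem:orb}~3) gives an open subgroup $U\subset\Pi$ and a surjection $U\to\Pi_{C'}$ onto a non-abelian group, through which $U\to H/H_i$ factors.

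Let $Y\to X$ be the cover with $\Pi_Y=U$. The group $\Pi_{C'}$ maps onto a free pro-$\ell$ group of rank two. By (a) and Lemma~\ref{lem:up}, the map $U\to\Pi_{C'}$ factors through a pencil on $Y$. Lemma~\ref{lem:desc} now gives (b).

\smallskip

\emph{Step 3: (a) holds in general.} Open subgroups of $F$ are free and non-abelian, so by Lemma~\ref{lem:desc} we may assume that $X=\bar X\smallsetminus D$ is good. By Step~1 we may assume $\ell\neq p$. We kill high powers of the local monodromies, by a count which is familiar from the theory of large groups, see \cite{OO08}.

Choose an inertia group along each component of $D$, and let $I_1,\dots,I_r\subset F$ be those of their images which are non-trivial. They are isomorphic to $\ZZ_\ell$. Choose an open normal subgroup $V\subset F$, of index $n$, with $[I_j:I_j\cap V]\ge2r$ for all $j$. The procyclic groups $V\cap\gamma I_j\gamma^{-1}$, $\gamma\in F$, fall into at most $n/2$ conjugacy classes of $V$, while $V$ is free of rank $>n$. So the quotient $Q$ of $V$ by all of them has deficiency at least two.

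Take a smooth projective alteration $\bar Y\to\bar X$ such that the preimage $Y$ of $X$ satisfies $\rho(\Pi_Y)\subset V$. An inertia group along a divisor in $\bar Y\smallsetminus Y$ maps into the pro-$\ell$ fundamental group of the complement of $D$ in a strict henselization of $\bar X$. By Abhyankar's lemma this group is abelian and generated by the inertia groups of the branches of $D$. Abelian subgroups of $F$ are procyclic, and the subgroups of a procyclic pro-$\ell$ group are totally ordered. So its image in $F$ is trivial or conjugate to some $I_j$.

By purity of the branch locus, $\Pi_Y\to Q$ therefore factors through $\Pi_{\bar Y}$, with open image. A non-zero class on $Q$ pulls back to an exceptional class on $\Pi_{\bar Y}$. By Steps~1 and~2 it factors through a pencil on $\bar Y$, which restricts to a pencil on $Y$. By Lemma~\ref{lem:up} the surjection $\Pi_Y\to\rho(\Pi_Y)$ factors through this pencil, and Lemma~\ref{lem:desc} gives (a).

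By Step~2, part (b) holds in general as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bns}]
Let $f_i$ be the pencil through which $\Pi\to H/H_i$ factors. By Corollary~\ref{cor:lin}~2) and Lemma~\ref{lem:orb}~4) the $f_i$ are hyperbolic, and the exceptional classes are exactly the non-zero classes which factor through some $f_i$. Any hyperbolic pencil with $\Pi_C\ne1$ gives an exceptional class, so it is one of the $f_i$ by Lemma~\ref{lem:desc}~1). This proves 1).

The group $f_*(N)$ contains $[\Pi_C,\Pi_C]$, so it is open if and only if no non-zero class on $\Pi_C$ vanishes on it. Thus 2) follows from Corollary~\ref{cor:lin}~3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume 1). By Proposition~\ref{prop:solv} some open subgroup of $\Pi$ has an exceptional class. By Proposition~\ref{prop:gen} and Lemma~\ref{lem:orb}~4) the corresponding cover has a hyperbolic pencil, and Lemma~\ref{lem:orb}~3) gives 2).

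Assume 2). Then an open subgroup $U\subset\Pi$ maps onto a free pro-$\ell$ group of rank two. In particular $\Pi$ is not solvable, which proves the last assertion of the theorem. Moreover $U$ maps onto $\FF_\ell[[\ZZ_\ell]]\rtimes\ZZ_\ell$, which is metabelian and not virtually nilpotent. Let $U_0\subset U$ be open and normal in $\Pi$. The quotient of $\Pi$ by the second derived subgroup of $U_0$ is as required in 1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:p}]
In 1) the group $[\Pi,\Pi]$ is finitely generated by Theorem~\ref{thm:bns}, and $d(\Pi_Y)\le d([\Pi,\Pi])+d(\Pi)$. Part 2) follows from Proposition~\ref{prop:gen}~(a).
\end{proof}

\section{Application to braid groups}\label{sec:braid}

\begin{lemma}\label{lem:exact}
Let $\rho:\Pi\to Q$ be a surjection with finitely generated kernel, where $Q$ is torsion free of deficiency at least two. Then there is a pencil $f:X\to C$ such that $\rho$ is the composite of $f_*$ and an isomorphism $\Pi_C\simeq Q$.
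\end{lemma}

\begin{proof}
By Lemma~\ref{lem:def}, Proposition~\ref{prop:gen} and Lemma~\ref{lem:up}, $\rho$ factors through a pencil, and $\Pi_C$ is non-abelian. The kernel of $\Pi_C\to Q$ is finitely generated and of infinite index. So it is finite by Lemma~\ref{lem:def}, hence trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:braid}]
Suppose that $\Pi$ is the pro-$\ell$ completion of $P_n(g)$. Forgetting strands gives surjections $P_n(g)\to P_m(g)$ with finitely generated kernels, and both properties survive pro-$\ell$ completion.

If $g=1$, the group $P_2(1)$ is the product of $\ZZ^2$ and a free group of rank two. By Lemma~\ref{lem:exact} some proper curve has a free pro-$\ell$ fundamental group of rank two. This is impossible for $\ell\ne p$.

Let $g\ge2$ and let $\Sigma$ be the closed surface of genus $g$. By Lemma~\ref{lem:exact} the first two strands give pencils $f_j:X\to C_j$, where $\Pi_{C_j}$ is the pro-$\ell$ completion of $\pi_1(\Sigma)$. They are distinct, as $P_n(g)\to\pi_1(\Sigma)^2$ is onto. So $X\to C_1\times C_2$ is surjective, and it induces an injection on $\QQ_\ell$-cohomology.

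The class of the diagonal in $H^2(\Sigma^2,\ZZ)$ is a sum of cup products of classes of degree one, and its component in $H^1\otimes H^1$ is non-zero. So the same sum defines a non-zero class $\delta\in H^2(C_1\times C_2,\QQ_\ell)$. On the other hand the class of the diagonal vanishes on the configuration space, hence in $H^2(P_n(g),\ZZ)$. Since $H^2(\Pi,\ZZ/\ell^m)\to H^2(P_n(g),\ZZ/\ell^m)$ is injective for all $m$, the pullback of $\delta$ to $X$ vanishes. This is a contradiction.
\end{proof}

\section{Some remarks}\label{sec:rmks}

\begin{remark}\label{rmk:orb}
Let $X$ be smooth, $\ell\ne p$, and let $f:X\to C$ be a pencil. For $c\in C$ let $m_c$ be the largest power of $\ell$ which divides the multiplicities of all components of $f^{-1}(c)$. By the proof of Lemma~\ref{lem:orb}, Abhyankar's lemma and purity, $\Pi/N_f$ classifies the Galois covers of $C$ of $\ell$-power degree whose ramification index over each $c$ divides $m_c$. For instance, a pencil over a proper curve of genus one is hyperbolic if and only if some $m_c$ is greater than one.
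\end{remark}

\begin{remark}
Let $E$ be a local field of residue characteristic $\ell$, of either characteristic. The image of a continuous representation $\pi_1(X)\to{\rm GL}_r(E)$ has an open pro-$\ell$ subgroup. So if this image is solvable and not virtually nilpotent, Theorem~\ref{thm:main} shows that a finite \'etale cover of $X$ fibres over a hyperbolic curve.
\end{remark}

Our method treats one prime at a time. It does not control cohomology with $\FF_\ell$-coefficients in towers of degree prime to $\ell$, and so it leaves the following open.

\begin{question}
If the prime to $p$ fundamental group of a normal variety over $k$ is solvable, is it virtually nilpotent?
\end{question}

\end{document}
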